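\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\renewcommand{\mod}{\operatorname{mod}}
\newcommand{\proj}{\operatorname{proj}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\RHom}{\operatorname{\mathsf{R}Hom}}
\newcommand{\thick}{\operatorname{thick}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\gldim}{\operatorname{gldim}}
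\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\Kb}{\mathrm{K}^{\mathrm{b}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ul}{\underline}

\begin{document}
\title{Invertible polynomials and Orlov's block conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16E35, 16G50, 14F08, 14J33}

\begin{abstract}
We prove that the maximally graded singularity category of an invertible polynomial in $n$ variables has a full strong exceptional collection consisting of at most $n+1$ blocks. This was conjectured by Orlov, and proved by Kravets for $n\le3$. The main case is that of loop polynomials. We factor the Serre functor into $n$ commuting twists and build a strong exceptional collection from them. The resulting collection is then realised inside a tensor product of derived categories of type $A$, where it can be rearranged one factor at a time. As applications we obtain fractionally Calabi--Yau algebras of global dimension at most $n$, cluster tilting subcategories and higher Auslander algebras.
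\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Invertible polynomials and exceptional collections}
Invertible polynomials are the weighted homogeneous polynomials with an isolated critical point that have as many monomials as variables. They are the input of Berglund--H\"ubsch mirror symmetry. We work over an algebraically closed field $k$ of characteristic zero. We take the classification of Kreuzer and Skarke \cite{KS} as the definition, with the usual convention on the exponents.

\begin{definition}
Let $a_1,\dots,a_n\ge2$. The polynomials
\[x_1^{a_1}x_2+\dots+x_{n-1}^{a_{n-1}}x_n+x_n^{a_n}\quad\text{and}\quad x_1^{a_1}x_2+\dots+x_{n-1}^{a_{n-1}}x_n+x_n^{a_n}x_1\]
are called a \emph{chain} ($n\ge1$) and a \emph{loop} ($n\ge2$). An \emph{invertible polynomial} is a sum of chains and loops in disjoint sets of variables.
\end{definition}

Let $W\in S=k[x_1,\dots,x_n]$ be invertible. Its \emph{maximal grading group} $L$ is the abelian group generated by the degrees $\vec x_i$ of the variables and an element $\vec c$, subject to the relations that each monomial of $W$ has degree $\vec c$. We put $R=S/(W)$ and study the singularity category
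\[\cS=\cS(W):=\Db(\mod^LR)/\Kb(\proj^LR),\]
which is also the homotopy category of $L$-graded matrix factorisations of $W$.

\begin{definition}
A finite set $\mathcal E$ of objects of $\cS$ is a \emph{full strong exceptional collection with at most $b$ blocks} if the following hold.
\begin{enumerate}[\rm(1)]
\item $\mathcal E$ generates $\cS$ as a thick subcategory.
\item $\End(X)=k$ and $\Hom(X,Y[d])=0$ for all $X,Y\in\mathcal E$ and $d\ne0$.
\item There is a \emph{level function} $\lambda:\mathcal E\to\{0,\dots,b-1\}$ such that $\lambda(X)<\lambda(Y)$ whenever $X\neq Y$ and $\Hom(X,Y)\ne0$.
\end{enumerate}
The \emph{blocks} are the fibres of $\lambda$. Each consists of mutually orthogonal objects.
\end{definition}

The following conjecture is recorded in \cite[Section 1.1]{Kr}. Its point is that the bound does not depend on the exponents.

\begin{conjecture}[Orlov]\label{conj}
For an invertible polynomial $W$ in $n$ variables, $\cS(W)$ has a full strong exceptional collection with at most $n+1$ blocks.
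\end{conjecture}

Kravets \cite{Kr} proved this for $n\le3$. For sums of powers of the variables it follows from the description of $\cS$ by Futaki and Ueda \cite{FU}. Several weaker statements have been studied. Hirano and Ouchi \cite{HO} constructed full strong exceptional collections for all chains; see also \cite{AT}. Habermann and Smith \cite{HS} did so in two variables. Favero, Kaplan and Kelly \cite{FKK} constructed full exceptional collections for all invertible polynomials. These are strong under a Gorenstein condition, which for a loop means $a_1=\dots=a_n$.

Our main result settles Conjecture \ref{conj}.

\begin{theorem}\label{intro main} {\rm (Theorem \ref{main})}
Let $W$ be an invertible polynomial in $n$ variables. Then $\cS(W)$ has a full strong exceptional collection with at most $n+1$ blocks.
\end{theorem}

The bound is optimal when the exponents are large (Corollary \ref{cor}). If one forgets the blocks, one is left with the existence of a tilting object, as predicted by Takahashi and by Lekili and Ueda \cite{LU}.

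\subsection{Invertible polynomials and replicated algebras}
For a finite dimensional algebra $A$, the replicated algebra $A^{(r)}$ is the triangular matrix algebra with $r+1$ copies of $A$ on the diagonal and with $DA=\Hom_k(A,k)$ just below it. Chan, Iyama and Marczinzik \cite{CIM} read the successive copies of $A$ as successive twists of $A$ by the Nakayama functor $\nu$. They splice the triangles relating these twists into one total complex, and so turn a periodicity $\nu^\ell\simeq[m]$ into a finite resolution over $A^{(\ell-1)}$.

We borrow the heuristic of using a Nakayama-twisted copy, and our construction resembles a replicated algebra along factors of $\nu$. The Serre functor of $\cS$ is $\nu=t_1\cdots t_n$, where $t_i=(-\vec x_i)[1]$. For $W=x^a$, the objects $t_1k,\dots,t_1^{a-1}k$ have as endomorphism algebra the replicated algebra $B=k^{(a-2)}$. In general the $n$ directions are coupled, because the functor which is a shift is $t_i^{a_i}t_{i+1}$ and not $t_i^{a_i}$. We therefore keep in each direction both $B$ and its Nakayama twist, as in the duplicated algebra $B^{(1)}$, and let the preceding coordinate decide which copy is used (Remark \ref{duplicated}). This rule involves only neighbouring coordinates, so it makes sense on a loop. Fullness is proved using iterated extensions of consecutive twists.

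This gives a strong collection with many blocks. To reduce their number, we realise its endomorphism algebra in a tensor product of derived categories of type $A$, and replace linear quivers by zigzags. The level function is modelled on the Morse index of a real morsification in the sense of A'Campo and Gusein-Zade \cite{A,GZ}, but no geometry enters the proofs. The use of twisted coordinate subspaces as objects follows \cite{FU,HS,Kr}.

The theorems of \cite{CIM} are not needed for Theorem \ref{intro main}. They give the last part of the following application.

\begin{corollary} {\rm (Corollary \ref{cor})}
Let $W$ be an invertible polynomial in $n$ variables. Then $\cS(W)\simeq\Db(\mod A)$ for a fractionally Calabi--Yau algebra $A$ with $\gldim A\le n$, and $\cS(W)$ has an $n$-cluster tilting subcategory. Infinitely many replicated algebras of $A$ are higher Auslander algebras.
\end{corollary}

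Section 2 contains preliminaries. We construct the first collection in Section 3 and rearrange it into blocks in Section 4. Section 5 gives examples.

\section{Preliminaries on singularity categories}

We write $\Hom^*(X,Y)=\bigoplus_d\Hom(X,Y[d])$, and $X\sim Y$ if $X$ is isomorphic to a shift of $Y$. We say that $X$ is \emph{built from} $X_1,\dots,X_r$ if it is an iterated extension of one shift of each $X_j$. In this case each of $X,X_1,\dots,X_r$ lies in the thick subcategory generated by the others.

The following facts are standard; see \cite{AR,BFK,B,Kr,O}.

\begin{proposition}\label{facts}
Let $W$ be an invertible polynomial in $n$ variables.
\begin{enumerate}[\rm(1)]
\item The category $\cS$ is algebraic, and the spaces $\Hom^*(X,Y)$ are finite dimensional. We have $[2]\simeq(\vec c)$, and $\nu=(-\vec x_1-\dots-\vec x_n)[n]$ is a Serre functor.
\item $\cS=\thick\{k(\vec l)\mid\vec l\in L\}$.
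\item Let $W=W'+W''$ in disjoint variables. The tensor product $\boxtimes$ of matrix factorisations is exact in each variable, and we have $k(\vec l')\boxtimes k(\vec l'')\sim k(\vec l'+\vec l'')$ and
\[\Hom^*(X'\boxtimes X'',Y'\boxtimes Y'')\simeq\Hom^*(X',Y')\otimes\Hom^*(X'',Y'').\]
\end{enumerate}
\end{proposition}

We also use tilting theory \cite{Ke}: if $T$ is the direct sum of a strong exceptional collection in an algebraic triangulated category, then $\RHom(T,-)$ gives an equivalence $\thick T\simeq\Db(\mod\End T)$.

\emph{Until Section \ref{last}, $W$ is a chain or a loop.} For a loop, indices are read modulo $n$. The group $L/\Z\vec c$ is finite and generated by $\vec x_1$. Thus Proposition \ref{facts} gives the following criterion.

\begin{lemma}\label{criterion}
A thick subcategory of $\cS$ which contains some $k(\vec l)$ and is closed under the twist $(-\vec x_1)$ is equal to $\cS$.
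\end{lemma}

Call $I\subset\{1,\dots,n\}$ \emph{sparse} if it contains no two consecutive indices and, in the case of a chain, does not contain $n$. The indices $i\in I$ are \emph{heads}, the indices $i+1$ with $i\in I$ are \emph{tails}, and the other indices are \emph{free}. For sparse $I$, the quotient $M_I=S/(x_j\mid j\notin I)$ is an $R$-module. For $v\in\Z^n$ put
\[E(I,v)=M_I\Big(-\sum_iv_i\vec x_i\Big)\Big[\sum_iv_i\Big].\]
Thus $\nu$ adds $1$ to each entry of $v$. Let $e_1,\dots,e_n$ be the standard basis of $\Z^n$, with $e_{n+1}=0$ for a chain.

When we compare objects which differ only at a few consecutive indices, we display only these entries of $v$ and underline the heads.

\begin{lemma}\label{relations}
Fix $i$, put $a=a_i$, and display the entries at $i$ and $i+1$.
\begin{enumerate}[\rm(1)]
\item $E(I,v+ae_i+e_{i+1})\sim E(I,v)$.
\item There are triangles $(\ul p,u)\to(p,u)\to(\ul{p+1},u)\to(\ul p,u)[1]$. Hence $(\ul1,u)$ is built from $(1,u),\dots,(p-1,u),(\ul p,u)$ for each $p\ge1$.
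\item If $i-1$ is not a head, then $(\ul{a+1},u)$ is built from $(1,\ul u),\dots,(a,\ul u)$.
\item If $W$ is a chain, $i=n$ and $n-1$ is not a head, then $0$ is built from the objects with $v_n=1,\dots,a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) follows from $(\vec c)\simeq[2]$, and (2) from the exact sequence $0\to M_I(-\vec x_i)\to M_I\to M_{I\setminus\{i\}}\to0$.

For (3) and (4), let $I$ be the set of heads of the $a$ listed objects, and put $\mathfrak a=(x_j\mid j\notin I\cup\{i\})$. A twist of $C=S/(\mathfrak a,x_i^a)$ is built from these objects. Modulo $\mathfrak a$, the polynomial $W$ is $x_i^ax_{i+1}$ in (3) and $x_n^a$ in (4). So the generators of $\mathfrak a$ form an $R$-regular sequence, and $R/\mathfrak aR$ is zero in $\cS$. In (4) we have $C=R/\mathfrak aR$. In (3) there is an exact sequence $0\to M_J(-a\vec x_i)\to R/\mathfrak aR\to C\to0$ with $J=(I\cup\{i\})\setminus\{i+1\}$.
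\end{proof}

Next we compute morphisms. For sparse $I$ and $J$, a \emph{standard monomial} is an expression $\chi^s\prod_ix_i^{r_i}\theta_i^{\epsilon_i}$ with $s\in\Z$ such that
\begin{enumerate}[$\bullet$]
\item $0\le r_i<a_i$ for $i\in I\cap J$, and $r_i=0$ otherwise;
\item $\epsilon_i=1$ for $i\in J\setminus I$, $\epsilon_i=0$ if $i\in I$ or $i-1\in I\cap J$, and $\epsilon_i\in\{0,1\}$ otherwise.
\end{enumerate}

\begin{lemma}\label{ext}
Let $X=E(I,v)$ and $Y=E(J,v')$.
\begin{enumerate}[\rm(1)]
\item $\Hom^*_{\cS}(X,Y)$ has a basis consisting of the standard monomials for which there is $\kappa\in\Z^n$ with $s=\sum_i\kappa_i$ and
\begin{equation}\label{lattice}
m_i:=v'_i-v_i-\epsilon_i+r_i=a_i\kappa_i+\kappa_{i-1}\quad\text{for all }i,
\end{equation}
where $\kappa_0=0$ for a chain. Such a monomial has degree $d=2s+\sum_i(r_i-m_i)$.
\item Those with $s\ge0$ are images of morphisms in $\Db(\mod^LR)$, and those with $s>0$ span the kernel of the restriction
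\[\Hom^*_{\Db(\mod^LR)}(X,Y)\to\Hom^*_{\Db(\mod^LS)}(X,Y).\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $W=\sum_{j\notin I}x_jw_j$, assigning the $i$-th monomial to $x_i$ if $i\notin I$ and to $x_{i+1}$ if $i\in I$. By Tate's resolution \cite{T}, the sum of all groups $\Ext^*_R(M_I,M_J(\vec l))$ is the cohomology of
\[M_J\otimes\textstyle\bigwedge(\theta_j\mid j\notin I)\otimes k[\chi]\quad\text{with differential}\quad\sum_jx_j\theta_j+\chi\sum_jw_j\,\partial/\partial\theta_j.\]
Here $x_i$, $\theta_j$ and $\chi$ have cohomological degrees $0,1,2$ and twists $\vec l=\vec x_i,-\vec x_j,-\vec c$. Inverting $\chi$ computes morphisms in $\cS$, and putting $\chi=0$ computes $\Ext_S$.

Since all $a_i\ge2$ and $J$ is sparse, $w_j$ acts on $M_J$ as $x_{j-1}^{a_{j-1}}$ if $j-1\in I\cap J$, and as zero otherwise. So the complex is a tensor product over $k[\chi]$. For $i\in J\setminus I$, the factor in $x_i$ and $\theta_i$ reduces to the single class $\theta_i$. For $i\in I\cap J$, the factor in $x_i$ and $\theta_{i+1}$ is the Koszul complex of $\chi x_i^{a_i}$. The remaining factors have zero differential. The $x_i^{a_i}$ form a regular sequence. Hence the standard monomials are a basis of the cohomology in each positive power of $\chi$, and in every power once $\chi$ is inverted.

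Finally, a monomial gives a morphism from $X$ to a shift of $Y$ if and only if $\sum_im_i\vec x_i=s\vec c$ in $L$. By the presentation of $L$, this is the stated condition.
\end{proof}

\begin{definition}
A set of objects of a $k$-linear category is \emph{multiplicative} if there are elements $f_{XY}$ with $\Hom(X,Y)=kf_{XY}$ such that $f_{YZ}f_{XY}=f_{XZ}$ whenever $f_{XY}$ and $f_{YZ}$ are non-zero. Here $f_{XZ}=0$ is allowed.
\end{definition}

The endomorphism algebra of a multiplicative set is determined by the set of pairs $(X,Y)$ with $\Hom(X,Y)\neq0$.

We finish with type $A$; see \cite{H}. Let $\cD_N=\ul{\mod}^{\Z}k[y]/(y^N)\simeq\Db(\mod kA_{N-1})$. Its indecomposable objects are $X(p,q)=y^pk[y]/y^qk[y]$ for integers with $0<q-p<N$. We have $X(p,q)[1]\simeq X(q-N,p)$ and
\begin{equation}\label{hammock}
\Hom(X(p,q),X(p',q'))\ne0\iff q-N<p'\le p<q'\le q.
\end{equation}
This space is spanned by the map induced by inclusion, so the indecomposable objects form a multiplicative set. If $p,q,p',q'$ lie in a set of $N$ consecutive integers, it follows that $\Hom(X(p,q),X(p',q')[d])\neq0$ if and only if
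\begin{equation}\label{window}
d=0\text{ and }p'\le p<q'\le q,\qquad\text{or}\qquad d=1\text{ and }p<p'\le q<q'.
\end{equation}
Up to shift, $X(p,q)$ is the \emph{chord} joining the vertices $p$ and $q$ of an $N$-gon. The triangles $X(q,r)\to X(p,r)\to X(p,q)\to X(q,r)[1]$ show that two chords with a common vertex generate the third side. This gives the following.

\begin{lemma}\label{tree}
Two sets of chords which form connected graphs on the same set of vertices generate the same thick subcategory of $\cD_N$.
\end{lemma}

\section{Replicated collections}

\subsection{Admissible configurations}
We call $W$ \emph{bipartite} if it is a chain or a loop with $n$ even. Otherwise it is an \emph{odd loop}. Put
\[h_i=\begin{cases}1&\text{if $W$ is bipartite and $i$ is odd},\\ a_i+1&\text{if $W$ is bipartite and $i$ is even},\\ a_i&\text{if $W$ is an odd loop}.\end{cases}\]

\begin{definition}
A \emph{configuration} is a pair $X=(I,v)$ with $I$ sparse, $v_i=h_i$ for $i\in I$, and $1\le v_i\le a_i$ for $i\notin I$. We also write $X$ for $E(I,v)$. Its \emph{states} are
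\[\sigma_i=\begin{cases}-1&\text{if }v_i<h_i,\\0&\text{if }i\in I,\\1&\text{if }i\notin I\text{ and }v_i\ge h_i,\end{cases}\]
with $\sigma_0=-1$ for a chain. A free index $i$ is an \emph{upper defect} if $\sigma_{i-1}=-1$ and $v_i=a_i$. It is a \emph{lower defect} if $\sigma_{i-1}=1$ and $v_i=1$. A configuration without defects is \emph{admissible}.
\end{definition}

So at a free index of an admissible configuration, $v_i$ ranges over $1,\dots,a_i-1$ or over $2,\dots,a_i$, according to the preceding state. In the bipartite case $\sigma_i\ge0$ for odd $i$ and $\sigma_i\le0$ for even $i$.

For configurations $X=(I,v)$ and $Y=(J,v')$, with states $\sigma_i$ and $\sigma'_i$, write $X\vdash Y$ if the following hold for all $i$.
\begin{enumerate}[$\bullet$]
\item If $i\in J\setminus I$, then $v_i=h_i-1$.
\item If $i\in I\setminus J$, then $v'_i=h_i$.
\item If $i\notin I\cup J$, then either $v'_i=v_i$, or $v'_i=v_i+1$ and $i-1\notin I\cap J$.
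\end{enumerate}
Order the entries at $i$ by $\cdots<h_i-1<\ul{h_i}<h_i<\cdots$. If $X\vdash Y$, then no entry decreases. Hence $\sigma_i\le\sigma'_i$ for all $i$, and $\vdash$ has no non-trivial cycles.

Loops with $n$ even need a correction. In this case let $\cM$ be the set of configurations with $v_i=1$ for all odd $i$, and $v_i=a_i$ for all even $i\notin I$. Consider the following admissible configurations.
\begin{enumerate}[$\bullet$]
\item $F$ and $F^-$ have all even indices as heads, and have tails $v_i=1$ and $v_i=a_i$ respectively.
\item $G$ and $G^+$ have all odd indices as heads, and have tails $v_i=a_i$ and $v_i=1$ respectively.
\end{enumerate}
Then $F,G\in\cM$ and $F^-,G^+\notin\cM$. Lemma \ref{relations}(1) gives
\begin{equation}\label{serre}
\nu F^-\sim F\quad\text{and}\quad\nu G\sim G^+.
\end{equation}
From the definition of $\vdash$ we have
\begin{equation}\label{M}
X\in\cM\iff G\vdash X\iff X\vdash F.
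\end{equation}
Moreover, $F\vdash X$ implies $X=F$, $F^-\vdash X$ implies $X=F^-$, and $X\vdash G^+$ implies $X=G^+$.

Let $\mathcal A$ be the set of admissible configurations, with $F$ omitted if $W$ is an even loop. The aim of this section is the following result.

\begin{theorem}\label{tilting}
The category $\cS$ has a full strong exceptional collection $\{\widetilde X\mid X\in\mathcal A\}$ which is multiplicative and satisfies $\Hom(\widetilde X,\widetilde Y)\neq0\iff X\vdash Y$. Unless $W$ is an even loop, we have $\widetilde X=X$.
\end{theorem}

We begin with the morphisms.

\begin{proposition}\label{homs}
Let $X$ and $Y$ be admissible.
\begin{enumerate}[\rm(1)]
\item $\Hom(X,Y)$ is $k$ if $X\vdash Y$, and zero otherwise.
\item $\bigoplus_{d\ne0}\Hom(X,Y[d])$ is zero, unless $W$ is an even loop and either $X=F^-$ and $Y\in\cM$, or $X\in\cM$ and $Y=G^+$. In these cases it is one-dimensional.
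\item The admissible configurations form a multiplicative set.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply Lemma \ref{ext}. A solution of \eqref{lattice} with $\kappa=0$ exists if and only if $X\vdash Y$. It is then unique, and has $r=0$ and $d=0$.

Consider a solution with $\kappa\neq0$. We have
\[m_i=\begin{cases}r_i&\text{if }i\in I\cap J,\\ h_i-v_i-1&\text{if }i\in J\setminus I,\\ v'_i-h_i&\text{if }i\in I\setminus J,\\ v'_i-v_i-\epsilon_i&\text{otherwise}.\end{cases}\]
We claim the following.
\begin{enumerate}[(a)]
\item $-a_i\le m_i\le a_i-1$.
\item If $\sigma_i>\sigma'_i$, then $m_i<0$.
\item If $m_i=-a_i$, then $\sigma_{i-1}>\sigma'_{i-1}$.
\end{enumerate}
The first two are immediate. In (c) there are three possibilities. If $i\notin I\cup J$, then $v_i=a_i$, $v_i'=1$ and $\epsilon_i=1$. Admissibility gives $\sigma_{i-1}\ge0\ge\sigma'_{i-1}$, and these are not both zero since $\epsilon_i=1$. If $i\in J\setminus I$, then $h_i=1$ and $v_i=a_i$, so $\sigma_{i-1}\ge0$ and $\sigma'_{i-1}=-1$. If $i\in I\setminus J$, then $h_i=a_i+1$ and $v'_i=1$, so $\sigma_{i-1}=1$ and $\sigma'_{i-1}\le0$.

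Put $P=\max(0,\kappa_1,\dots,\kappa_n)$ and $Q=\max(0,-\kappa_1,\dots,-\kappa_n)$. By (a) and \eqref{lattice}, $P\ge1$ implies $Q\ge2P-1$, and $Q\ge1$ implies $P\ge2Q-2$. Hence $Q=1$ and $P\le1$.

Let $\kappa_i=-1$. Then $\kappa_{i-1}\in\{0,1\}$ by (a). If $\kappa_{i-1}=1$, then (a) forces $\kappa_{i-2}=-1$. If $\kappa_{i-1}=0$, then (c) and (b) give $\kappa_{i-2}=m_{i-1}<0$. Thus $\kappa$ is $-1$ at every second index going backwards, and never at two consecutive indices. This is impossible for a chain, where $\kappa_0=0$ and $\sigma_0=\sigma'_0$. It is also impossible for an odd loop. So $W$ is an even loop, $\kappa=-1$ on one parity class, and for $i$ in the other class
\[\kappa_i\in\{0,1\},\qquad m_i=a_i\kappa_i-1,\qquad m_{i+1}=\kappa_i-a_{i+1}.\]

Suppose that $\kappa=-1$ on the odd indices. Then $m$ is negative there, so $I$ contains no odd index. Let $i$ be even. If $\kappa_i=0$, then (c) gives $i\in I\setminus J$, and we get $v'_i=a_i$, $v_{i+1}=a_{i+1}$ and $v'_{i+1}=1$. Let $\kappa_i=1$. If $i\notin I$, then $v_i\ge2$ and $m_i\le a_i-2$, and if $i\in I\setminus J$, then $m_i<0$. So $i\in I\cap J$ and $r_i=a_i-1$, and again $v_{i+1}=a_{i+1}$ and $v'_{i+1}=1$. Therefore $X=F^-$ and $Y\in\cM$. Conversely, these formulas give exactly one solution for each $Y\in\cM$. Its degree is $\sum_{i\text{ odd}}(a_i-1)>0$.

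Suppose that $\kappa=-1$ on the even indices. Then $J$ contains no even index. Let $i$ be odd. If $\kappa_i=0$, then $i\in J\setminus I$, $v_i=1$ and $v'_{i+1}=1$, and either $i+1\in I$ or $v_{i+1}=a_{i+1}$. Let $\kappa_i=1$. If $i\notin J$, then $v_i'<a_i$ and $m_i\le a_i-2$, and if $i\in J\setminus I$, then $m_i<0$. So $i\in I\cap J$, $v_{i+1}=a_{i+1}$ and $v'_{i+1}=1$. Therefore $Y=G^+$ and $X\in\cM$. There is exactly one solution for each such $X$, of degree $\sum_{i\text{ even}}(a_i-1)>0$. This proves (1) and (2).

(3) Over $S$, a configuration is an external tensor product of objects $\psi_j=k(-j)[j]$ and $\phi=k[x_i](-h_i)[h_i]$ of the categories $\Db(\mod^\Z k[x_i])$. Apart from the identities, the morphisms between these are spanned by maps $\psi_j\to\psi_{j+1}$ and $\psi_{h_i-1}\to\phi\to\psi_{h_i}$. The last composite is non-zero, and we take it as the generator of $\Hom(\psi_{h_i-1},\psi_{h_i})$. For $X\vdash Y$, let $f_{XY}$ be the tensor product of these generators.

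If $X\vdash Y\vdash Z$, then a common head of $X$ and $Z$ is also a head of $Y$. It follows that $f_{YZ}f_{XY}$ is $f_{XZ}$ if $X\vdash Z$, and zero otherwise. Up to a non-zero scalar, $f_{XY}$ is the restriction of the standard monomial in (1). There is no solution with $s>0$ and $d=0$, so restriction from $R$ to $S$ is injective in degree zero by Lemma \ref{ext}(2). Hence the $f_{XY}$ lift to $\Db(\mod^LR)$ and satisfy the same relations there, and so also in $\cS$.
\end{proof}

\subsection{Chains and even loops}
Here all upper defects are odd and all lower defects are even.

\begin{lemma}\label{bipartite generation}
Let $W$ be bipartite.
\begin{enumerate}[\rm(1)]
\item A configuration without lower defects lies in the thick subcategory generated by the admissible configurations with at most as many even heads.
\item The admissible configurations generate $\cS$.
\end{enumerate}
\end{lemma}

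\begin{proof}
(1) We use induction on the number of even heads, and then on the number of defects. Let $i$ be an upper defect, and put $a=a_i$. The configurations obtained by replacing $v_i=a$ by $1,\dots,a-1$ have fewer defects. If $i$ is the end of a chain, we conclude by Lemma \ref{relations}(4).

If $i+1$ is not a head, then $u=v_{i+1}\ge2$. By Lemma \ref{relations}(2) it remains to consider $(\ul1,u)$ and $(\ul{a+1},u)\sim(\ul1,u-1)$, which have fewer defects. If $i+1$ is a head, then by Lemma \ref{relations}(3) it remains to consider $(\ul{a+1},a_{i+1}+1)\sim(\ul1,a_{i+1})$, which has fewer even heads. No lower defect is created in these steps.

(2) Let $\cN$ be generated by the admissible configurations. First, $\cN$ contains every configuration without upper defects. The argument is as in (1), counting odd heads instead. At a lower defect $i$ we replace $v_i=1$ by $2,\dots,a$. If $i+1$ is not a head, then $u=v_{i+1}<a_{i+1}$, and the remaining objects are $(\ul{a+1},u)$ and $(\ul1,u)\sim(\ul{a+1},u+1)$. If $i+1$ is a head, the remaining object is $(\ul{a+1},1)$. Together with (1), this shows that $\cN$ contains every configuration with at most one defect.

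By Lemma \ref{criterion}, it suffices to show $X'=E(I,v+e_1)\in\cN$ for admissible $X=(I,v)$. If $1\notin I$ and $v_1<a_1$, then $X'$ has at most one defect. If $1\in I$, then $X'$ is built from $X$ and $(I\setminus\{1\},v)$, which has at most one defect. If $1\notin I$ and $v_1=a_1$, then Lemma \ref{relations}(1) lets us replace the first two entries of $X'$ by $1$ and $v_2-1$. For $2\notin I$, the result has at most one defect. For $2\in I$, it is $(1,\ul{a_2})$. This is built from $(1,a_2)$ and $(1,\ul{a_2+1})$, which have at most one defect.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tilting} for bipartite $W$]
For chains, combine Proposition \ref{homs} and Lemma \ref{bipartite generation}. Let $W$ be an even loop. For $X\in\cM\setminus\{F\}$, define $\widetilde X$ by a triangle
\[\widetilde X\to X\xrightarrow{f_{XF}}F\to\widetilde X[1],\]
and put $\widetilde X=X$ for the other $X\in\mathcal A$.

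Let $X,Y\in\mathcal A$ with $X\ne F^-$ and $Y\neq G^+$. Then $\Hom^*(\widetilde X,F)=0$ and $\Hom^*(F,Y)=0$ by Proposition \ref{homs} and \eqref{M}. So we have isomorphisms
\begin{equation}\label{compare}
\Hom^*(X,Y)\to\Hom^*(\widetilde X,Y)\leftarrow\Hom^*(\widetilde X,\widetilde Y),
\end{equation}
and these spaces are concentrated in degree zero.

For $Y\in\cM$, Serre duality and $\nu F^-\sim F$ show that $f_{YF}$ induces a non-zero map $\Hom^*(F^-,Y)\to\Hom^*(F^-,F)$. Both spaces are one-dimensional, so $\Hom^*(F^-,\widetilde Y)=0$. Similarly, $\nu G\sim G^+$ shows that the composite of $f_{GF}=f_{XF}f_{GX}$ with a generator of $\Hom^*(F,G^+)$ is non-zero for $X\in\cM$. Hence $\Hom^*(F,G^+)\to\Hom^*(X,G^+)$ is bijective, and $\Hom^*(\widetilde X,G^+)=0$.

Thus the collection is strong, and the maps \eqref{compare} are bijective in degree zero for all $X,Y\in\mathcal A$. They are compatible with composition, so the collection is exceptional and multiplicative, with the stated morphisms.

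It remains to prove that $F$ lies in $\cN=\thick\{\widetilde X\mid X\in\mathcal A\}$. Let $I$ be the set of even indices. By Lemma \ref{relations}(1) we have $F\sim E(I,v)$, where $v_i=2$ for even $i$ and $v_i=a_i$ for odd $i$. Multiplication by $\prod_{i\in I}x_i^{a_i-1}$ on $M_I$ therefore gives a morphism $\mu$ from a shift of $F^-$ to $F$. It is a standard monomial, hence non-zero. So its cone $C$ satisfies $\Hom^*(C,F)=0$.

The cokernel of this multiplication has a filtration whose factors are, up to shift, the configurations with $v_i=a_i$ for odd $i$, in which each even index is a head or has value in $\{2,\dots,a_i\}$, and in which some even index is not a head. These have no lower defects. By Lemma \ref{bipartite generation}(1), $C$ lies in the thick subcategory generated by the admissible configurations other than $F^-$. This subcategory is generated by the exceptional object $F$ and $\cN'=\thick\{\widetilde X\mid X\ne F^-\}$, and $\Hom^*(\cN',F)=0$. As $\Hom^*(C,F)=0$, we get $C\in\cN'$. Since $F^-\in\cN$, it follows that $F\in\cN$.
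\end{proof}

\subsection{Odd loops}
Now $h_i=a_i$. Fix $i$ such that $i-1$ is not a head, and put $a=a_i$, $b=a_{i+1}$ and $c=a_{i+2}$. We use Lemma \ref{relations} in the following form.
\begin{enumerate}[(A)]
\item Each of $(1,u),\dots,(a-1,u),(\ul a,u),(\ul a,u+1),(a,u+1)$ lies in the thick subcategory generated by the others. Indeed, $(\ul1,u)\sim(\ul{a+1},u+1)$ is built from the first $a$ of them, and also from the last two.
\item The object $(\ul{a+1},b)$ is built from each of the following three lists:
\[(1,\ul b),\dots,(a,\ul b);\qquad(\ul a,b),(a,b);\qquad(1,b-1),\dots,(a-1,b-1),(\ul a,b-1).\]
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{tilting} for odd loops]
By Proposition \ref{homs}, we only have to show that the thick subcategory $\cN$ generated by the admissible configurations is $\cS$.

\emph{Step 1: $\cN$ contains every configuration $X$ without lower defects.}
We use induction on $\sum_jv_j$, and then on the number of indices which are not heads. Let $i$ be an upper defect. If $i+1$ is not a head, then $X=(a,u+1)$ with $u\ge1$, and we apply (A). If $i+1$ is a head, then $X=(a,\ul b)$, and we apply the first and third lists in (B). All other configurations which occur are smaller than $X$. In each of them $\sigma_{i-1}=-1$ and $\sigma_i\le0$, and $\sigma_{i+1}=1$ only if this was so in $X$. Hence they have no lower defects.

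\emph{Step 2: $\cN$ contains every configuration $X$ with exactly one lower defect.}
Let $i$ be this defect, and let $\tau(X)$ be the number of indices $j$ with $v_j=a_j$. We show that $X$ lies in the thick subcategory generated by configurations without lower defects, and configurations with exactly one lower defect and larger $\tau$. The claim then follows by descending induction on $\tau$. There are three cases.

(i) $X=(1,\ul b)$. Apply the first and second lists in (B). The configurations $(j,\ul b)$ with $j\ge2$ have no lower defects. The configurations $(\ul a,b)$ and $(a,b)$ can have one only at $i+2$, and they have $\tau=\tau(X)+1$.

(ii) $X=(1,u)$ with $u<b$. Apply (A). Only $(\ul a,u+1)$ and $(a,u+1)$ can have a lower defect, and only at $i+2$. This requires $u+1=b$, and then $\tau=\tau(X)+2$.

(iii) $X=(1,b)$. Apply (A). The other configurations with $v_{i+1}=b$ have no lower defects. We are left with $(*,b+1,w)\sim(*,1,w-1)$, where $*$ is $\ul a$ or $a$, and $w$ is the entry at $i+2$. If $i+2$ is not a head, then $w\ge2$, so this is a configuration. If $i+2$ is a head, this object is built from the configurations $(*,1,c-1)$ and $(*,1,\ul c)$. For $*=\ul a$ there is no lower defect. For $*=a$ there is exactly one, at $i+1$. The configuration is then of type (i) with $\tau=\tau(X)$, or of type (ii) with $\tau\ge\tau(X)-1$. One application of (i) or (ii) proves the assertion.

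\emph{Step 3.} Let $X=(I,v)$ be admissible, and put $X'=E(I,v+e_1)$. If $v_1<a_1$, then $X'$ has at most one lower defect. If $1\in I$, then $X'$ is built from $X$ and $(I\setminus\{1\},v)$, which has at most one lower defect. Otherwise $1\notin I$ and $v_1=a_1$, and we may replace the first two entries of $X'$ by $1$ and $v_2-1$. For $2\notin I$ this is a configuration, since $v_2\ge2$. For $2\in I$ it is built from $(1,a_2-1)$ and $(1,\ul{a_2})$. These configurations can have a lower defect only at $1$. Thus $X'\in\cN$ in all cases, and Lemma \ref{criterion} applies.
\end{proof}

\section{Collections with $n+1$ blocks}

\subsection{Relation with derived categories of type $A$}
Put $N_i=2a_i+1$ if $W$ is bipartite, and $N_i=2a_i$ if $W$ is an odd loop. Let
\[\cD=\Db\big(\mod\,kA_{N_1-1}\otimes\dots\otimes kA_{N_n-1}\big).\]
A \emph{word} is an external tensor product $y=y_1\boxtimes\dots\boxtimes y_n$ of indecomposable objects $y_i\in\cD_{N_i}$, its \emph{letters}. We have $\Hom^*(y,y')=\bigotimes_i\Hom^*(y_i,y'_i)$, and $\boxtimes$ is exact in each variable. So we may apply Lemma \ref{tree} at one position while keeping the other letters fixed.

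To an admissible configuration $X$ we attach a word $X^\square$. Its $i$-th letter is given by the following table, where $a=a_i$.
\[\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c}
\sigma_{i-1}&i\notin I,\ v_i=j&i\in I,\ W\text{ bipartite}&i\in I,\ W\text{ an odd loop}\\ \hline
-1&X(2j-1,2j+1)[j]&X(0,1)&X(1,2a-1)[a-1]\\
0&X(2j-1,2j)[j]&&\\
1&X(2j-2,2j)[j]&X(2a,2a+1)[a+1]&X(2a-2,2a)[a]
\end{array}\]

\begin{remark}\label{duplicated}
The letters in the first row with $1\le j\le a-1$ have endomorphism algebra $B=k^{(a-2)}$. Those in the third row with $2\le j\le a$ are their images under the Serre functor of $\cD_{N_i}$. Together they have the duplicated algebra $B^{(1)}$ as endomorphism algebra.
\end{remark}

For an odd loop, let $Z=(\emptyset,(a_1,\dots,a_n))$. It is admissible, and $Z\vdash Y$ only for $Y=Z$.

\begin{proposition}\label{boxes}
Let $X$ and $Y$ be admissible, with $X\neq Z$ if $W$ is an odd loop. If $X\vdash Y$, then each factor of $\Hom^*(X^\square,Y^\square)$ is $k$ in degree zero. Otherwise $\Hom^*(X^\square,Y^\square)=0$.
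\end{proposition}

\begin{proof}
Let $H_i$ be the $i$-th factor. We read off the following from \eqref{window}.
\begin{enumerate}[(a)]
\item Let $\sigma_{i-1}\le\sigma'_{i-1}$ and $i\notin I\cup J$. The first alternative in \eqref{window} holds exactly when $v_i'=v_i$. The second holds exactly when $v'_i=v_i+1$ and $(\sigma_{i-1},\sigma'_{i-1})\ne(0,0)$.
\item Let $\sigma_{i-1}\le\sigma'_{i-1}$ and $\sigma_i\le\sigma'_i$. If $i\in I\cap J$, then $H_i\ne0$. If $i\in J\setminus I$, then $H_i\neq0$ exactly when $v_i=h_i-1$. If $i\in I\setminus J$, then $H_i\ne0$ exactly when $v'_i=h_i$.
\item If $(\sigma_{i-1},\sigma'_{i-1})$ is $(0,-1)$ or $(1,0)$, then $H_i=0$. Indeed, $X(2j-1,2j)$ maps only to chords with the vertex $2j$, and receives maps only from chords with the vertex $2j-1$.
\end{enumerate}
In (a) and (b), the shifts in the table place $H_i$ in degree zero.

If $\sigma_i\le\sigma'_i$ for all $i$, the assertion follows from (a) and (b). Otherwise $X\not\vdash Y$, and we must show that some $H_i$ vanishes. Suppose not. By (c), $\sigma_i>\sigma'_i$ forces $(\sigma_i,\sigma'_i)=(1,-1)$, so $W$ is an odd loop and $v_i'<v_i$. Then (a) gives $\sigma_{i-1}>\sigma'_{i-1}$. Repeating this, all states of $X$ are $1$. Thus $X=Z$, a contradiction.
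\end{proof}

\subsection{Chains and even loops}

\begin{proposition}\label{even blocks}
Conjecture \ref{conj} holds if $W$ is bipartite.
\end{proposition}

\begin{proof}
By Proposition \ref{boxes}, the words $X^\square$ with $X\in\mathcal A$ form a strong exceptional collection, which is multiplicative by \eqref{hammock}. Its endomorphism algebra is that of the collection in Theorem \ref{tilting}. So $\cS$ is equivalent to the thick subcategory $\mathcal B\subset\cD$ which these words generate.

Fix the set of heads. The letters at different positions then vary independently, except that $F$, which has no free index, is omitted. Let $i$ be free and put $a=a_i$. The letters at $i$ form a path on the vertices in $\{1,\dots,2a\}$ which have the parity of $i$. We replace them by
\begin{equation}\label{zigzag}
X(p,q)\quad\text{with}\quad1\le p<q\le2a,\quad p\equiv q\equiv i\ \ (\mathrm{mod}\ 2),\quad p+q\in\{2a,2a+2\}.
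\end{equation}
These form the path $1,\,2a-1,\,3,\,2a-3,\dots$ for odd $i$, and the path $2a,\,2,\,2a-2,\,4,\dots$ for even $i$. We do this one position at a time. By Lemma \ref{tree}, the new words still generate $\mathcal B$.

Each vertex is either a left end of all its chords \eqref{zigzag}, or a right end of all of them. We shift the letters at heads and tails as follows, and assign weights.
\begin{enumerate}[$\bullet$]
\item A chord \eqref{zigzag} has weight $0$ if $p+q=2a+2$, and weight $1$ if $p+q=2a$.
\item Let $i$ be odd. The head is $X(0,1)[-1]$, of weight $0$. The tails have weight $1$. They are $X(r,r+1)$ for left ends $r$, and $X(r,r+1)[1]$ for right ends $r$.
\item Let $i$ be even. The head is $X(2a,2a+1)[1]$, of weight $1$. The tails have weight $0$. They are $X(r-1,r)[-1]$ for left ends $r$, and $X(r-1,r)$ for right ends $r$.
\end{enumerate}
By \eqref{window}, all morphisms between these letters have degree zero. Between distinct letters they are as follows.
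\begin{enumerate}[$\bullet$]
\item For all $i$: from a chord of weight $0$ to an adjacent chord of weight $1$.
\item For odd $i$: from the head to $X(1,2a-1)$ and to the tail $X(1,2)$, both of weight $1$; and from a chord to the tails at its ends.
\item For even $i$: to the head from $X(2,2a)$ and from the tail $X(2a-1,2a)$, both of weight $0$; and from a tail to the chords at its vertex.
\end{enumerate}
So the new collection is strong. Let $\lambda(y)\in\{0,\dots,n\}$ be the sum of the weights of the letters of $y$.

No morphism in the list lowers the weight. One which preserves it goes between a free letter and a tail. If $\Hom(y,y')\ne0$ and this happens at $i$, then $i-1$ is a head in exactly one of $y$ and $y'$, so the weight rises at $i-1$. Hence $\lambda$ is a level function.
\end{proof}

\subsection{Odd loops}
Let $W$ be an odd loop. At the position $i$, with $a=a_i$, we use the letters
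\[\alpha_j=X(j,2a-j),\qquad\beta_j=X(j-1,2a-j),\qquad\gamma_j=X(j-1,2a-1-j)\]
of $\cD_{2a}$, where $1\le j\le a$ for $\beta_j$, and $1\le j\le a-1$ otherwise. They are three consecutive columns of the Auslander--Reiten quiver.

\begin{lemma}\label{mesh}
\begin{enumerate}[\rm(1)]
\item A non-zero morphism of degree zero between distinct letters goes strictly upwards in the order $\alpha<\beta<\gamma$.
\item The only other morphisms of non-zero degree are those of the form $\gamma_j\to\alpha_j[1]$.
\item The only letters with a non-zero morphism to or from $\beta_1$ are $\alpha_1$, $\beta_1$ and $\gamma_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sums $p+q$ are $2a$, $2a-1$ and $2a-2$ in the three columns, and the shift lowers $p+q$ by $2a$. By \eqref{hammock}, a non-zero morphism lowers $p+q$ by a number between $0$ and $2a-2$. The value $0$ occurs only for endomorphisms, and the value $2a-2$ only for the target $X(q-2a+1,p+1)$. This gives (1) and (2), and (3) is then immediate from \eqref{hammock}.
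\end{proof}

Put $\mathsf O=\{\alpha_j\mid j\text{ odd}\}\cup\{\gamma_j\mid j\text{ even}\}$ and $\mathsf E=\{\alpha_j\mid j\text{ even}\}\cup\{\gamma_j\mid j\text{ odd}\}$. These are the letters with two odd ends and with two even ends. Call a chord \emph{ordinary} if it is not $\alpha_1$, $\beta_1$ or $\gamma_1$.

\begin{definition}\label{good}
A word in the letters $\alpha_j,\beta_j,\gamma_j$ is \emph{good} if, read cyclically,
\begin{enumerate}[$\bullet$]
\item $\alpha_1$ is followed by some $\alpha_j$ or $\beta_j$;
\item $\gamma_1$ is followed by some $\beta_j$ or $\gamma_j$;
\item $\beta_1$ is followed by a letter in $\mathsf E$;
\item an ordinary letter is followed by a letter in $\mathsf O$.
\end{enumerate}
\end{definition}

The word $z=\gamma_1\boxtimes\dots\boxtimes\gamma_1$ is good, and $z\sim Z^\square$.

\begin{lemma}\label{same span}
The good words other than $z$ generate the same thick subcategory $\mathcal B\subset\cD$ as the words $X^\square$ with $X\in\mathcal A\setminus\{Z\}$.
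\end{lemma}

\begin{proof}
We ignore shifts. In $X^\square$, a head has the letter $\alpha_1$ if $\sigma_{i-1}=-1$, and $\gamma_1$ if $\sigma_{i-1}=1$. An index with $\sigma_i=1$ has the letter $\beta_1$ if it is a tail, and $\gamma_1$ if it is free. We make two rounds of substitutions, one position at a time, using Lemma \ref{tree}. Neither round affects $z$.

In the first round, fix all states and all letters away from $i$. If $(\sigma_{i-1},\sigma_i)=(-1,-1)$, the letters at $i$ form a path on $1,3,\dots,2a-1$. We replace them by $\mathsf O$, which is the path $2a-1,\,1,\,2a-3,\,3,\dots$. If $(\sigma_{i-1},\sigma_i)=(1,-1)$, they form a path on $2,4,\dots,2a-2$. We replace them by $\mathsf E\setminus\{\gamma_1\}$, which is a path on the same vertices.

Let $\mathsf U=\{X(2j-1,2j)\mid1\le j\le a\}$ be the set of letters of tails. We have now obtained exactly the cyclic words in which
\begin{enumerate}[$\bullet$]
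\item $\alpha_1$ is followed by a letter in $\mathsf O\cup\mathsf U$;
\item $\gamma_1$ is followed by a letter in $\mathsf E\cup\mathsf U$;
\item $\beta_1$ is followed by a letter in $\mathsf E$, and an ordinary letter by one in $\mathsf O$.
\end{enumerate}
The heads are the letters followed by a letter in $\mathsf U$.

In the second round we change only ordinary letters which follow $\alpha_1$ or $\gamma_1$. This does not alter the condition on the next letter. Each of the four sets
\[(\mathsf O\cup\mathsf U)\setminus\{\alpha_1,\beta_1\},\quad\{\alpha_j,\beta_j\mid j\ge2\},\quad(\mathsf E\cup\mathsf U)\setminus\{\gamma_1,\beta_1\},\quad\{\beta_j,\gamma_j\mid j\ge2\}\]
is a tree on the vertices $1,\dots,2a-2$. After $\alpha_1$ we replace the first set by the second, and after $\gamma_1$ the third by the fourth. The result is the set of good words.
\end{proof}

In a good word every $\beta_j$ is preceded by $\alpha_1$ or $\gamma_1$. Call these two positions a \emph{pair}, and give each of them weight $\frac12$. An unpaired letter $\alpha_j$ has weight $0$, and an unpaired letter $\gamma_j$ has weight $1$. Let $\lambda(y)\in\{0,\dots,n\}$ be the sum of the weights.

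\begin{lemma}\label{odd levels}
Let $y\ne y'$ be good words with $y\neq z$ and $\Hom^*(y,y')\ne0$. Then $\Hom^*(y,y')$ is concentrated in degree zero, and $\lambda(y)<\lambda(y')$.
\end{lemma}

\begin{proof}
Suppose that $(y_i,y'_i)=(\gamma_j,\alpha_j)$. Then $y_{i-1}\ne\alpha_1$ and $y'_{i-1}\ne\gamma_1$. If also $y_{i-1}\neq\gamma_1$ and $y'_{i-1}\ne\alpha_1$, then one of these two letters is $\beta_1$ and the other is ordinary, because one of $\gamma_j,\alpha_j$ lies in $\mathsf O$ and the other in $\mathsf E$. This contradicts Lemma \ref{mesh}(3). So $y_{i-1}=\gamma_1$ or $y'_{i-1}=\alpha_1$, and Lemma \ref{mesh}(1),(2) give $(y_{i-1},y'_{i-1})=(\gamma_1,\alpha_1)$. Repeating this yields $y=z$, which is excluded. Hence every factor of $\Hom^*(y,y')$ lies in degree zero.

Next we show that no weight decreases. If $y'_i$ has weight $0$, then $y_i=y'_i$. If $y_i$ were paired, then $y_i=\alpha_1$, and $y_{i+1}$ would be a $\beta$ while $y'_{i+1}$ is an $\alpha$. This contradicts Lemma \ref{mesh}(1), so $y_i$ has weight $0$. Similarly, if $y_i$ has weight $1$, then $y'_i=y_i$. If $y_i'$ were paired, then $y_{i+1}$ would be a $\gamma$ and $y'_{i+1}$ a $\beta$. So $y'_i$ has weight $1$.

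Finally, suppose that $\lambda(y)=\lambda(y')$. Then all weights agree, so $y$ and $y'$ have the same unpaired positions and the same letters there. Since $n$ is odd, there is an unpaired position. Therefore $y$ and $y'$ have the same pairs, and their letters $\beta_j$ agree by Lemma \ref{mesh}(1). The first letter of a pair is determined by the preceding letter, since each rule in Definition \ref{good} allows exactly one of $\alpha_1$ and $\gamma_1$. Thus $y=y'$, a contradiction.
\end{proof}

\begin{proposition}\label{odd blocks}
Conjecture \ref{conj} holds if $W$ is an odd loop.
\end{proposition}

\begin{proof}
Let $T_0\in\cS$ and $T_0^\square\in\cD$ be the direct sums of the objects $X$ and $X^\square$ over $X\in\mathcal A\setminus\{Z\}$. By Theorem \ref{tilting}, Proposition \ref{boxes} and multiplicativity, they have the same endomorphism algebra $\Lambda$. For the same reason $\RHom(T_0,Z)$ and $\RHom(T_0^\square,Z^\square)$ are isomorphic $\Lambda$-modules, concentrated in degree zero. We obtain an equivalence
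\[\Phi:\mathcal B\simeq\Db(\mod\Lambda)\simeq\thick T_0\quad\text{with}\quad\Hom^*(\Phi y,Z)\simeq\Hom^*(y,Z^\square)\ \text{ for }y\in\mathcal B.\]
Write $z=Z^\square[e]$, and consider the objects $\Phi y$ for good $y\ne z$, together with $Z[e]$. They generate $\cS$ by Lemma \ref{same span} and Theorem \ref{tilting}. The same theorem gives $\Hom^*(Z,T_0)=0$. By Lemma \ref{odd levels}, they form a strong exceptional collection with level function $\lambda$, where $Z[e]$ has level $\lambda(z)=n$.
\end{proof}

\subsection{The main theorem and higher Auslander algebras}\label{last}

\begin{theorem}\label{main}
Let $W$ be an invertible polynomial in $n$ variables. Then $\cS(W)$ has a full strong exceptional collection with at most $n+1$ blocks.
\end{theorem}

\begin{proof}
Chains and loops are covered by Propositions \ref{even blocks} and \ref{odd blocks}. Let $W=W'+W''$ in $n'+n''$ variables, and take collections for $W'$ and $W''$ with levels in $\{0,\dots,n'\}$ and $\{0,\dots,n''\}$. By Proposition \ref{facts}(3), the objects $X'\boxtimes X''$ form a strong exceptional collection with level function $\lambda(X')+\lambda(X'')$. The thick subcategory which they generate contains all $k(\vec l)$, so the collection is full.
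\end{proof}

Let $T$ be the direct sum of this collection, and put $A=\End(T)$ and $\vec x=\vec x_1+\dots+\vec x_n$. Since $L/\Z\vec c$ is finite, there are infinitely many $\ell\ge3$ such that $\ell\vec x=r\vec c$ for an integer $r$. Here $r/\ell$ is the sum of the weights of the variables when $W$ has weight $1$, so $0<2r\le n\ell$. Put $m=n\ell-2r$.

\begin{corollary}\label{cor}
\begin{enumerate}[\rm(1)]
\item $A$ is $(m,\ell)$-fractionally Calabi--Yau, and $\gldim A\le n$.
\item If the sum of the weights is less than $\frac12$, then every full strong exceptional collection in $\cS$ has at least $n+1$ blocks.
\item $\add\{T(j\vec x)\mid j\in\Z\}$ is an $n$-cluster tilting subcategory of $\cS$.
\item $A^{(\ell-1)}$ is a higher Auslander algebra of global dimension $\ell+m-1$, and $A^{(\ell-2)}$ is $(\ell+m-2)$-representation-finite.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) We have $\nu^\ell\simeq(-r\vec c)[n\ell]\simeq[m]$. A collection with $b$ blocks has an endomorphism algebra of global dimension at most $b-1$, since the highest level drops at each step of a minimal projective resolution.

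(2) Let $A'$ be the endomorphism algebra of a collection with $b$ blocks. The cohomology of $\nu^\ell A'\simeq A'[m]$ lies in degrees at least $-\ell\cdot\gldim A'$. Hence $b-1\ge m/\ell>n-1$.

(3) Put $\nu_n=\nu[-n]=(-\vec x)$. By \cite[Theorem 1.23]{I}, if $\gldim A\le n$ and $H^0(\nu_n^{-j}A)=0$ for some $j>0$, then $\add\{\nu_n^jA\mid j\in\Z\}$ is $n$-cluster tilting in $\Db(\mod A)$. This applies since $\nu_n^{-\ell}A\simeq A[2r]$.

(4) By \cite[Theorem 3.1 and Proposition 3.7]{CIM}, this holds for every twisted $(m,\ell)$-Calabi--Yau algebra of finite global dimension with $\ell\ge3$ and $m\ge0$.
\end{proof}

\section{Examples}

\begin{example}
Let $W=x_1^2x_2+x_2^2x_1$. There are five admissible configurations: $F$, $F^-$, $G$, $G^+$ and $K=(\emptyset,(1,2))$. After removing $F$, the blocks are $\{\widetilde G,G^+\}$, $\{\widetilde K\}$ and $\{F^-\}$. The endomorphism algebra is the radical square zero algebra of a quiver of type $D_4$ with central vertex $\widetilde K$.
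\end{example}

\begin{example}
Let $W=x_1^2x_2+x_2^2x_3+x_3^3x_1$. There are twelve good words.
\[\renewcommand{\arraystretch}{1.2}
\begin{array}{c|l}
\lambda&\text{good words}\\ \hline
0&\alpha_1\alpha_1\alpha_1,\ \alpha_1\alpha_1\alpha_2\\
1&\beta_2\alpha_1\alpha_1,\ \alpha_1\beta_2\alpha_1,\ \alpha_1\alpha_1\beta_2,\ \alpha_1\alpha_1\beta_3,\ \alpha_1\beta_1\alpha_2\\
2&\beta_1\gamma_1\gamma_1,\ \gamma_1\beta_1\gamma_1,\ \gamma_1\gamma_1\beta_1,\ \alpha_1\beta_2\gamma_2\\
3&\gamma_1\gamma_1\gamma_1
\end{array}\]
\end{example}

\begin{example}
Let $W$ be the loop with $n=5$ and all $a_i=2$, which defines the Klein cubic threefold. Counting the good words with no, one and two pairs gives
\[\sum_yt^{\lambda(y)}=(1+t^5)+5t(1+t^3)+10t^2(1+t)=(1+t)^5.\]
So the six blocks have sizes $1,5,10,10,5,1$.
\end{example}

For small exponents fewer blocks may suffice. In the first example, a bipartite orientation of $D_4$ gives a collection with two blocks.

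\begin{problem}
Determine the least number of blocks of a full strong exceptional collection in $\cS(W)$ when the sum of the weights is at least $\frac12$.
\end{problem}

\end{document}
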